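\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}

\title{Constant-Round Massively Parallel Algorithms for\\ Approximate Shortest Paths in Unweighted Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that all-pairs shortest paths in unweighted undirected graphs can be $2$-approximated in $O(1)$ rounds of the Congested Clique. For unweighted graphs, this settles the question of [BCCDL, PODC'24] whether a constant approximation is possible in constant time. We also compute $(1+\eps)$-approximate single-source distances in $O(1)$ rounds, both in the Congested Clique and in the MPC model with linear memory per machine. The previous bounds were $O(\log\log\log n)$ rounds for a large constant ratio [BCCDL, PODC'24], and $\poly(\log\log n)$ rounds for the ratios $2+\eps$ and $1+\eps$ [DP, PODC'20; DM, SPAA'24].

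The technical core is a procedure that sorts the short paths of a graph into groups of small diameter and small total size. It resembles the degree-dependent sampling behind the $2$-ruling set algorithm of [CKPU, DISC'23]: groups computed from a linear-size sample accommodate nearly all paths, and six repetitions accommodate the rest. Once every group has been sparsified, we can afford to explore all combinations of many short paths at once. Four such phases replace graph exponentiation.
\end{abstract}

\section{Introduction}
This paper studies how fast distances can be approximated with all-to-all communication. Let $G=(V,E)$ be an unweighted undirected graph with $n$ nodes and $m$ edges, and let $d(u,v)$ be the distance between $u$ and $v$. An \emph{$\alpha$-approximation} of this distance is a number between $d(u,v)$ and $\alpha\cdot d(u,v)$. The all-pairs shortest paths problem (APSP) asks for such a number for every pair of nodes. The single-source problem (SSSP) asks for one for every pair that contains a given source.

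We give a $2$-approximation of APSP that takes $O(1)$ rounds in the Congested Clique. Bui, Chandra, Chang, Dory, and Leitersdorf~\cite[Question~1.1]{BCCDL} asked whether any constant ratio can be achieved in constant time. They obtained a ratio of $7^4+\eps$ in $O(\log\log\log n)$ rounds and a ratio of $O(\log^{\eps}n)$ in $O(1)$ rounds. To our knowledge, no faster constant approximation was known even for unweighted graphs and a single source. A ratio below $2$ would separate distance $2$ from distance $4$. It would therefore multiply Boolean matrices in $O(1)$ rounds~\cite{DHZ,CDKL}, which is not known to be possible.

In the Congested Clique~\cite{LPPP}, every node of $G$ is a processor that starts out knowing its own edges. Time is divided into rounds, and in one round each processor may send a separate $O(\log n)$-bit word to each other processor. At the end, every node must know the estimates of its own distances.

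Most of our algorithm needs little total memory, so it also applies to the Massively Parallel Computation (MPC) model~\cite{KSV,GSZ}, which we define in Section~\ref{sec:impl}. We prove the following.

\begin{theorem*}[Main Theorem]
Let $\eps,\mu>0$ be constants. In unweighted undirected graphs, randomized $O(1)$-round algorithms compute (1) a $2$-approximation of APSP in the Congested Clique, (2) a $(1+\eps)$-approximation of all distances from any $O(\sqrt n)$ sources in the Congested Clique, and (3) a $(1+\eps)$-approximation of SSSP in the MPC model with $O(n)$ words per machine and $O(m+n^{1+\mu})$ words in total. The algorithms succeed with high probability (w.h.p.).\footnote{That is, the failure probability is at most $n^{-c}$ for any constant $c$ fixed in advance.}
\end{theorem*}

The constants in the round complexities are very large, and we have not tried to reduce them. We do not settle the question of~\cite{BCCDL} for weighted graphs. There, the additive error in Lemma~\ref{lem:emulator} would grow with the heaviest edge, and our argument fails.

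\subsection{Previous Works on Approximate Shortest Paths}
The early APSP algorithms for the Congested Clique use matrix multiplication and take polynomially many rounds~\cite{CKKLPS}. Polylogarithmic time was reached for $(1+\eps)$-approximate SSSP by~\cite{BFKL}. Then~\cite{CDKL} obtained $O(\log^2 n)$ rounds for $(1+\eps)$-approximate distances from $O(\sqrt n)$ sources, and for $(2+\eps)$-approximate unweighted APSP. Dory and Parter~\cite{DP} solved both problems in $\poly(\log\log n)$ rounds in unweighted graphs.

Constant-round spanner constructions give an $O(\log n)$-approximation of APSP~\cite{DFKL,CZ}. The algorithm of~\cite{BCCDL} starts from there and reduces the ratio to $O(\log^{2^{-t}}n)$ in $O(t)$ rounds, also in weighted graphs. Cho, Dory, Maus, and de~Vos~\cite{CDMV} recently gave a deterministic constant approximation in $O(\log\log\log n)$ rounds.

In MPC with $\widetilde O(n)$ words per machine, Dory and Matar~\cite{DM} compute $(1+\eps)$-approximate unweighted SSSP in $\poly(\log\log n)$ rounds with $\widetilde O((m+n^{1+\mu})n^{\mu})$ total memory. This was derandomized in~\cite{CDMV}. Chang and Quek~\cite{CQ} obtain a constant ratio for weighted graphs in $O(\log\log n)$ rounds with $\widetilde O(m+n^{1+\mu})$ total memory. These works also treat the setting with just one large machine, which we do not.

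\subsection{A High-Level Overview of the Techniques}
Let $k$ be a small power of $n$. The main task is to give every node $v$, for a radius $R$, either its ball of radius $R$ or $k$ nodes within distance $O(R)$. A spanner reduces this task to the case $R=O(\log n)$, but doubling the radius would still take $\Theta(\log\log n)$ rounds.

There is a known way to multiply the radius by $h$ in one step~\cite{CFGLLO,CZ,BCCDL}. Split the edges into bins of size $O(n/h)$ and send every $h$-tuple of bins to its own machine. Every path of $h$ edges is then seen by some machine. The number of tuples is affordable only if there are $n^{1+O(1/h)}$ edges, and a spanner of this size has stretch $\Theta(h)$. On the other hand, there are \emph{emulators} of this size that have constant stretch on all distances above $\poly(h)$. The difficulty is that building an emulator seems to require the very balls that we are looking for.

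We get around this by building emulators locally. Suppose that the nodes know shortest paths to everything within radius $r$. We partition all these paths into groups of diameter $O(hr)$ that have $n^{1+O(1/h)}$ nodes in total. A group with $k$ nodes solves the task for the nodes that own its paths. A smaller group fits on one machine, which computes an emulator for it. Each path of length $r$ is now represented inside a single emulator, and hence inside a single bin. The $h$-tuples of bins therefore reveal a superset of the ball of radius $hr$, from which the exact ball can be recovered. With $h=R^{1/4}$, four phases reach radius $R$.

Our procedure for finding the groups resembles, and takes its node-sampling rate from, the $2$-ruling set algorithm of Cambus, Kuhn, Pai, and Uitto~\cite{CKPU}. They sample nodes of degree $\Delta$ with probability $1/\sqrt\Delta$, solve a linear-size instance on one machine, and show by counting that the unresolved part of each degree class shrinks by a power of $\Delta$. Constantly many repetitions then suffice, whatever $\Delta$ is. In our setting, the degree of a node is the size of its ball. Nodes sampled with probability $1/\sqrt\Delta$ hit all balls of size about $\Delta$, and we describe groups in terms of these nodes alone. There are few such descriptions. Consequently, groups that fit a linear-size sample of the paths fit all but a $\Delta^{-1/4}$ fraction of them. This union bound is the Occam argument of~\cite{BEHW}, used in the manner of filtering~\cite{LMSV}. Contracting each degree class onto sampled nodes was used for spanners in~\cite{DFKL}, and the sequential routine that forms groups is due to Awerbuch and Peleg~\cite{AP}.

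The remaining steps adapt known tools. The balls give a constant approximation through a skeleton graph, as in~\cite{BCCDL}. The constant approximation lets us build a hopset with constant hopbound, which yields the ratio $1+\eps$. Finally, the ratio $2$ for all pairs comes from cutting a shortest path into three parts.

\section{Parallel Ball-Growing}\label{sec:balls}
Fix a constant $\gamma\le 1/10$ such that $1/\gamma$ is an integer, and let $k=\lceil n^\gamma\rceil$. Hidden constants may depend on $\gamma$ and $\eps$. We assume that $n$ is large enough, and $c$ denotes a large enough constant. We write $d_F$ for distances in a graph $F$ and $B_F(v,r)=\{x: d_F(v,x)\le r\}$, and we omit the subscript when $F=G$. This section and the next describe what is computed. Section~\ref{sec:impl} shows that it takes $O(1)$ rounds.

\begin{definition}[Small Balls and Witnesses]
A ball is \emph{small} if it has fewer than $k$ nodes. A \emph{$D$-witness} for $v$ in $F$ is a set of $k$ nodes of $B_F(v,D)$.
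\end{definition}

For now, we assume that the target radius is $h^4=O(\log n)$ for an integer $h\ge1$. Section~\ref{sec:radius} lifts this assumption. Let
\[
s=7h/\gamma,\qquad \lambda=n^{1/s},\qquad D=15s^4 .
\]
Since $s=O(\log^{1/4}n)$, the value $\lambda$ exceeds every fixed power of $\log n$.

In Algorithm~\ref{alg:grow}, a node is either \emph{active} or \emph{set aside}. When the phase with radius $r$ starts, each active node $v$ holds the small ball $B_F(v,r)$ and one shortest path to every node of this ball. We call these the \emph{stored paths} and $v$ their \emph{owner}. For a group $g$ of stored paths, $F_g$ denotes the union of the paths in $g$.

\begin{algorithm}[htb]
\caption{Parallel Ball-Growing}\label{alg:grow}
\begin{algorithmic}[1]
\Statex \textbf{Input}: An unweighted graph $F$ on $V$, given as follows. Each node $v$ is either active and holds the small ball $B_F(v,1)$, or is set aside and holds an $h^4$-witness.
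\For{$r=1,h,h^2,h^3$}
\State Partition the stored paths into groups (Lemma~\ref{lem:groups}).\label{l:group}
\State If $F_g$ has at least $k$ nodes, set aside the owner of every path in $g$, with $k$ nodes of $F_g$ as its witness.\label{l:big}
\State For every other group $g$, compute an emulator $H_g$ of $F_g$ (Lemma~\ref{lem:emulator}). Pack these emulators into bins (Lemma~\ref{lem:bins}).\label{l:pack}
\State For every $h$-tuple of bins and every active $v$, list the nodes within distance $D$ of $v$ in the union of the tuple, stopping at $k$ nodes. Let $T(v)$ be the union of the lists of $v$.\label{l:tuples}
\State For all active $v$ simultaneously: if $|T(v)|\ge k$, set $v$ aside with $k$ nodes of $T(v)$ as its witness. Otherwise, if $T(v)$ contains a node that was set aside before this line, set $v$ aside with the witness of that node.\label{l:aside}
\State Each active $v$ collects $B_F(x,1)$ for all $x\in T(v)$. A breadth-first search of depth $hr$ in $F[T(v)]$ gives its new ball and its new stored paths.\label{l:bfs}
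\EndFor
\Statex \textbf{Output}: The balls of the active nodes and the witnesses of the other nodes.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:grow}
W.h.p., at the end of Algorithm~\ref{alg:grow}, every active node $v$ holds the ball $B_F(v,h^4)$ and this ball is small, and every other node holds a $5D$-witness in $F$.
\end{theorem}

\subsection{Structural Properties of the Groups and Bins}
We first state what we need from the groups. The construction and the proof are in Section~\ref{sec:count}.

\begin{lemma}\label{lem:groups}
W.h.p., the groups in Line~\ref{l:group} partition the stored paths, any two nodes of the same $F_g$ are within distance $15sr$ in $F$, and $\sum_g|V(F_g)|\le3\lambda^5n$.
\end{lemma}

For the emulators, we use the construction of Thorup and Zwick~\cite{TZ}. It is known that a constant multiplicative stretch allows an additive error polynomial in $s$~\cite{BP,EGN}. We include a short proof of the version that we need.

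\begin{lemma}\label{lem:emulator}
For every unweighted graph $J$ with $N$ nodes, one can compute a weighted graph $H$ on the same nodes, with at most $4sN^{1+1/s}$ edges, such that $d_J(x,y)\le d_H(x,y)\le 7(d_J(x,y)+s^3)$ for all $x,y$.
\end{lemma}
\begin{proof}
Let $\ell=\lceil\log_2(s+1)\rceil$ and $\nu=N^{1/(2^\ell-1)}\le N^{1/s}$. Let $A_0=V(J)$ and $A_\ell=\emptyset$. For $0\le i\le\ell-2$, form $A_{i+1}$ by keeping each node of $A_i$ independently with probability $\nu^{-2^i}$. Thus, for $i<\ell$, a node is in $A_i$ with probability $\nu^{1-2^i}$. For every $i<\ell$, join each node $x$ to a nearest node $p_i(x)$ of $A_i$, if one is reachable. Also join $x,y\in A_i$ whenever $d_J(x,y)<d_J(x,A_{i+1})$. The weight of an edge is the distance of its endpoints in $J$, so $d_H\ge d_J$.

There are at most $\ell N$ edges of the first kind. For $i\le\ell-2$ and $x\in A_i$, scan $A_i$ by increasing distance from $x$. In expectation, at most $\nu^{2^i}$ nodes precede the first node of $A_{i+1}$. So level $i$ has at most $N\nu$ edges of the second kind in expectation. The expected number of pairs in $A_{\ell-1}$ is at most $N^2\nu^{2-2^\ell}=N\nu$ as well. The expected size is thus at most $2\ell N\nu\le2sN^{1+1/s}$, and we resample until the size is at most twice this bound.

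Given $x$, let $i$ be the largest index with $d_J(x,A_i)\le5^i$, and let $t=5^i\le5^{\log_2s}\le s^3$. By maximality, $d_J(x,A_{i+1})>5t$. If $d_J(x,y)\le t$, then $d_J(y,p_i(y))\le2t$, and hence
\[
d_J(p_i(x),p_i(y))\le4t<d_J(p_i(x),A_{i+1}).
\]
So $p_i(x)$ and $p_i(y)$ are equal or adjacent in $H$, and $d_H(x,y)\le t+4t+2t=7t$. Now follow a shortest path by such jumps, each with the value $t$ of its starting node. Every jump but the last advances exactly $t$ steps at cost at most $7t$. The last one costs at most $7s^3$.
\end{proof}

The two size bounds together leave us with few tuples to explore.

\begin{lemma}\label{lem:bins}
W.h.p., the emulators in Line~\ref{l:pack} can be packed into bins, without splitting any of them, so that there are at most $k$ different $h$-tuples of bins and each has at most $2n$ edges.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:groups} and~\ref{lem:emulator}, the emulators have at most $4s\lambda\cdot3\lambda^5n$ edges in total. Each has fewer than $k^2\le n/h$ edges. Write them down one after another, cut the sequence into intervals of length $n/h$, and put each emulator into the bin of the interval in which it starts. (If there are no edges, use one empty bin.) Every bin has at most $2n/h$ edges, and there are at most $12sh\lambda^6+1\le\lambda^7$ bins. Tuples may repeat bins, so their number is at most $\lambda^{7h}=n^\gamma\le k$.
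\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grow}]
We claim that before phase $j$, which has $r=h^{j-1}$, each active node $v$ holds the small ball $B_F(v,r)$ with shortest paths, and every other node holds a $jD$-witness. This is true for $j=1$, and the case $j=5$ is the theorem. Consider phase $j\le4$, and note that $h\le s$ and $r\le s^3$.

The witnesses from Line~\ref{l:big} are within distance $15sr\le D$. Emulators do not shorten distances, so $T(v)\subseteq B_F(v,D)$. Hence, Line~\ref{l:aside} produces $(j+1)D$-witnesses.

Suppose that $v$ is still active after Line~\ref{l:aside}. Then none of its lists was cut short, and every node of $T(v)$ was active after Line~\ref{l:big}. Let $y\in B_F(v,hr)$, and choose nodes $v=x_0,x_1,\dots,x_h=y$ with $d_F(x_i,x_{i+1})\le r$. We show by induction on $i$ that $x_i$ is within distance $7i(r+s^3)$ of $v$ in the union of some $i$ bins. Since $7h(r+s^3)\le D$, this statement implies $x_i\in T(v)$.

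The statement is trivial for $i=0$. If it holds for some $i<h$, then $x_i\in T(v)$, so $x_i$ was active after Line~\ref{l:big}. Therefore, $x_i$ owns a stored path to $x_{i+1}$, and the group $g$ of this path has fewer than $k$ nodes. Lemma~\ref{lem:emulator} gives $d_{H_g}(x_i,x_{i+1})\le7(r+s^3)$, and adding the bin of $H_g$ completes the induction.

We conclude that $B_F(v,hr)\subseteq T(v)$, so this ball is small. Shortest paths from $v$ to nodes of the ball stay inside the ball, so Line~\ref{l:bfs} computes it exactly.
\end{proof}

\subsection{Counting the Ungrouped Paths}\label{sec:count}
We now construct the groups. For a power of two $\Delta$, an active node $v$, its ball, and its stored paths have \emph{class $\Delta$} if $\Delta\le|B_F(v,r)|<2\Delta$. The classes are processed separately and in parallel. If $\Delta<\lambda^5$, the stored paths of each node form a group of their own. If $\Delta\ge\lambda^5$, we run Algorithm~\ref{alg:group}.

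\begin{algorithm}[htb]
\caption{Path-Grouping for a class $\Delta\ge\lambda^5$}\label{alg:group}
\begin{algorithmic}[1]
\State Every node of $V$ joins the set $X$ of \emph{hubs} independently with probability $1/\sqrt\Delta$.
\State Every node $y$ that lies in a ball of class $\Delta$ picks one such ball and a hub $\phi(y)$ in it. The \emph{trace} of a stored path $P$ of class $\Delta$ is $\{\phi(y):y\in P\}$.
\For{six iterations, while class $\Delta$ has $M>0$ ungrouped paths}
\State Sample each ungrouped path independently with probability $p=\min\{1,\frac{n}{(r+1)M}\}$.
\State Compute the family $\mathcal Z$ of Lemma~\ref{lem:coarsen} for the sampled traces. Open a new group for each $Z\in\mathcal Z$.
\State Every ungrouped path, sampled or not, whose trace is contained in some $Z\in\mathcal Z$ joins the group of the first such $Z$.
\EndFor
\end{algorithmic}
\end{algorithm}

By Lemma~\ref{lem:chernoff}, w.h.p.\ $|X|\le2n/\sqrt\Delta$ and every ball of class $\Delta$ contains a hub. We fix hubs with these properties. Then $d_F(y,\phi(y))\le2r$, so any two hubs of one trace are within distance $5r$. Moreover, w.h.p.\ each iteration samples at most $2n/(r+1)$ paths, so the sampled traces take $O(n)$ words.

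The next lemma is the coarsening argument of~\cite{AP}, with weights chosen to control two sums at once.

\begin{lemma}\label{lem:coarsen}
For any collection of traces, one can compute a family $\mathcal Z$ of nonempty sets of hubs such that
\begin{enumerate}
\item every trace of the collection is contained in a member of $\mathcal Z$,
\item $\sum_{Z\in\mathcal Z}|\phi^{-1}(Z)|\le3\lambda n$ and $\sum_{Z\in\mathcal Z}|Z|\le3\lambda n/\sqrt\Delta$, and
\item for every $Z\in\mathcal Z$, any two nodes of $\phi^{-1}(Z)$ are within distance $15sr$ in $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Give a hub $x$ the weight $w(x)=|\phi^{-1}(x)|+\sqrt\Delta$. Each hub has weight at least $3$, and $w(X)\le3n$. While the collection is nonempty, do the following. Let $Y_0$ be a remaining trace, and let $Y_{j+1}\supseteq Y_j$ be the union of the remaining traces that meet $Y_j$. Take the first $j$ with $w(Y_{j+1})\le\lambda w(Y_j)$. We have $j<s$, since otherwise $w(Y_s)>3\lambda^s=3n$. Add $Z=Y_{j+1}$ to $\mathcal Z$, call $Y_j$ its \emph{kernel}, and delete all traces that meet the kernel.

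The deleted traces lie in $Z$, which proves the first property. Later kernels are unions of traces that avoid $Y_j$, so the kernels are disjoint. Hence $\sum_Zw(Z)\le\lambda w(X)\le3\lambda n$, which gives both parts of the second property. Finally, every hub of $Z$ is within distance $5rs$ of $Y_0$. Two nodes of $\phi^{-1}(Z)$ are therefore within distance $2(2r+5rs)+5r\le15sr$.
\end{proof}

The bound on $\sum|Z|$ says that $\mathcal Z$ has a much shorter description than the sample. This forces it to fit most of the unsampled paths too.

\begin{lemma}\label{lem:shrink}
If an iteration starts with $M$ ungrouped paths, then w.h.p.\ it ends with at most $M/\Delta^{1/4}$.
\end{lemma}
\begin{proof}
Condition on the earlier iterations. If $p=1$, all paths get grouped, so assume $pM=n/(r+1)$. Let $\tau=3\lambda n/\sqrt\Delta$. A family of nonempty sets of total size at most $\tau$ can be written with at most $2\tau$ symbols, each a node or a separator. So there are at most $(n+2)^{2\tau}$ candidates for $\mathcal Z$.

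Call a candidate \emph{bad} if more than $M/\Delta^{1/4}$ ungrouped paths have a trace that is contained in none of its members. A bad candidate can be the output only if none of these paths is sampled. This has probability at most $e^{-\xi}$, where $\xi=n/((r+1)\Delta^{1/4})\ge\sqrt n$. As $\Delta\ge\lambda^5$ and $r=O(\log n)$,
\[
\frac{2\tau\ln(n+2)}{\xi}=\frac{6\lambda(r+1)\ln(n+2)}{\Delta^{1/4}}\le\frac{6(r+1)\ln(n+2)}{\lambda^{1/4}}\le\frac12 .
\]
By a union bound, the output is bad with probability at most $e^{-\xi/2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:groups}]
A class $\Delta\ge\lambda^5$ starts with fewer than $2\Delta n$ paths. By Lemma~\ref{lem:shrink}, at most $2n/\Delta^{1/4}\le n/(r+1)$ are left after five iterations. If any are left, the sixth iteration has $p=1$ and groups them all. The paths in the group of $Z$ use only nodes of $\phi^{-1}(Z)$. By Lemma~\ref{lem:coarsen}, these groups satisfy the distance bound, and they have at most $18\lambda n\log_2n$ nodes over all iterations and classes.

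A group of a class $\Delta<\lambda^5$ spans one ball of radius $r$, which has fewer than $2\lambda^5$ nodes. The total is at most $2\lambda^5n+18\lambda n\log_2n\le3\lambda^5n$.
\end{proof}

\subsection{Radius Reduction}\label{sec:radius}
We now handle arbitrary radii. A \emph{scale} is a number $R\in\{1,16,16^2,\dots\}$ with $R\le16n$. Let $C_0=75(7/\gamma)^4$, so that $5D=C_0h^4$. Like~\cite{BCCDL}, we recover an exact ball from the subgraph induced by an approximate one.

\begin{lemma}\label{lem:scales}
W.h.p., for every scale $R$, every node $v$ obtains either a $C_0R$-witness in $G$, or the ball $B(v,R)$ with exact distances. In the second case, the ball is small.
\end{lemma}
\begin{proof}
Use Lemma~\ref{lem:spanner} to compute a spanner $G_{\mathrm{sp}}$ of $G$ with $O(n)$ edges and stretch at most $R_0$, where $R_0=O(\log n)$ is a power of $16$. If $R\le R_0$, we run Algorithm~\ref{alg:grow} with $F=G$ and $h=R^{1/4}$. The nodes with $|B(v,1)|\ge k$ are set aside at the start.

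If $R>R_0$, let $q=R/R_0$ and $h=R_0^{1/4}$. Let $F$ join all pairs at distance at most $q$ in $G$, so that $B_F(v,j)=B(v,jq)$ for all integers $j\ge0$. We have
\[
B_F(v,1)\subseteq B_{G_{\mathrm{sp}}}(v,R)\subseteq B_F(v,h^4).
\]
If the middle set has at least $k$ nodes, it provides an $h^4$-witness in $F$. Otherwise, $v$ collects the subgraph of $G$ induced by this set and finds $B_F(v,1)$ by breadth-first search. This is a valid input for Algorithm~\ref{alg:grow}.

In both cases, Theorem~\ref{thm:grow} gives $v$ a $C_0R$-witness in $G$ or the small set $B(v,R)$. In the latter event, a search in $G[B(v,R)]$ gives the exact distances.
\end{proof}

\section{From Balls to Distances}\label{sec:dist}
\subsection{A Constant Approximation}
We use a variant of the skeleton graph of~\cite{BCCDL}. A node whose component has fewer than $k$ nodes has no witness, so it learns all its distances at the largest scale. For pairs that involve such a node we put $\delta=d$, and we ignore these components in this subsection.

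Every other node $v$ gets a witness at some scale. Let $R(v)$ be the smallest such scale, and let
\[
b(v)=\max\{1,R(v)/16\},\qquad \pi(v)=C_0R(v)\le C_1b(v),\qquad\text{where } C_1=16C_0 .
\]
Node $v$ knows $B(v,b(v))$ with exact distances, because this is a small ball of the previous scale or just its neighborhood. These balls have total size $O(m+nk)$.

Sample each node into a set $A$ with probability $(c\ln n)/k$. W.h.p., $|A|=O(n^{1-\gamma}\log n)$, and the witness of each $v$ at scale $R(v)$ contains a node $p(v)\in A$. Thus $d(v,p(v))\le\pi(v)$. The \emph{skeleton} is a weighted graph on $A$. For every $x$ and every $y\in B(x,b(x))$, it has an edge $\{p(x),p(y)\}$ of weight $\pi(x)+d(x,y)+\pi(y)$. We drop loops and keep the lightest of parallel edges. By Lemma~\ref{lem:spanner}, we can compute an $O(1/\gamma)$-spanner $\Sigma$ of the skeleton with $O(|A|^{1+\gamma})=O(n)$ edges. Define
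\[
\delta(u,v)=\begin{cases}d(u,v)&\text{if } d(u,v)\le b(u),\\ \pi(u)+d_\Sigma(p(u),p(v))+\pi(v)&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:const}
There is a constant $C$ such that w.h.p.\ $d(u,v)\le\delta(u,v)\le C\cdot d(u,v)$ for all $u,v$.
\end{lemma}
\begin{proof}
The lower bound follows from the triangle inequality. For the upper bound, let $d=d(u,v)$ be finite and larger than $b(u)$, and let $P$ be a shortest $u$--$v$ path.

For $x\in P$, the ball $B(x,\pi(u)+d)$ contains the witness of $u$, so it is not small. On the other hand, $b(x)=1$ or $B(x,b(x))$ is small. Hence $b(x)\le\pi(u)+d\le(C_1+1)d$, and so $\pi(x)=O(d)$.

Walk along $P$ from $x_0=u$, moving from $x_j$ exactly $b(x_j)$ steps ahead to $x_{j+1}$, until a last and possibly shorter move reaches $x_q=v$. Every move gives a skeleton edge or a loop. So the skeleton distance from $p(u)$ to $p(v)$ is at most $d+2\sum_{j=0}^q\pi(x_j)$. The terms with $j\le q-2$ sum to at most $C_1\sum_{j\le q-2}b(x_j)\le C_1d$. The last two terms are $O(d)$, as are $\pi(u)$ and $\pi(v)$. Passing to $\Sigma$ loses a constant factor.
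\end{proof}

\subsection{Reducing the Number of Hops}\label{sec:hopset}
Let $d_J^{(\beta)}(u,v)$ be the least weight of a $u$--$v$ walk with at most $\beta$ edges in $J$. We now add weighted edges to $G$ so that walks with constantly many edges are almost shortest. Such a set of edges is called a \emph{hopset}. As in~\cite{EN,HP}, it is based on a hierarchy of samples. The estimate $\delta$ tells each node in advance which part of a level it needs, so that we do not have to go through the distance scales one by one.

Let $\ell=1/\gamma$, $A_0=V$, and $A_\ell=\emptyset$. For $1\le i<\ell$, form $A_i$ by keeping each node of $A_{i-1}$ independently with probability $n^{-\gamma}$. Let $\rho_i(x)=d(x,A_i)$ and $K=\lceil ck\ln n\rceil$. By Lemma~\ref{lem:chernoff}, w.h.p.\ for all $x$ and $i<\ell$, at most $K$ nodes of $A_i$ are closer to $x$ than $\rho_{i+1}(x)$. This has the following consequence for every function $f\ge d$.
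\begin{itemize}
\item[($*$)] If $y\in A_i$ and $f(x,y)<\rho_{i+1}(x)$, then $y$ is among the $K$ nodes of $A_i$ nearest to $x$ under $f$.
\end{itemize}
Here and below, lists of nearest nodes break ties by identifier and leave out infinite values.

Assume $\eps\le1$, and define the constants
\[
\eta=(1+\eps)^{1/\ell}-1,\quad C'=2C+2,\quad t=\lceil2CC'/\eta\rceil,\quad \beta_0=0,\quad\beta_i'=2t(\beta_i+1)+2,\quad\beta_{i+1}=2\beta_i'+1 .
\]
Start with $G_0=G$. For $i=0,\dots,\ell-1$, obtain $G_{i+1}$ from $G_i$ in three steps.
\begin{enumerate}
\item Join each $x$ with $\rho_i(x)<\infty$ to the node $p_i(x)\in A_i$ that minimizes $\delta(x,\cdot)$, by an edge of weight $\delta(x,p_i(x))\le C\rho_i(x)$. Call the resulting graph $G_i'$.
\item Each $x\in A_i$ finds the $K$ nodes of $A_i$ nearest to it under $d^{(\beta_i')}_{G_i'}$. It records a directed \emph{link} to each of them, weighted by this value.
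\item Let $U_i(x)$ be the $K$ nodes of $A_i$ nearest to $x$ under $\delta$. Each $x\in A_i$ collects the links of the nodes in $U_i(x)$. It adds an edge to every node of $U_i(x)$ that it can reach over these links, weighted by the shortest such route.
\end{enumerate}

\begin{lemma}\label{lem:hopset}
The graph $G_\ell$ has $m+O(nK)$ edges, and w.h.p.\ $d(u,v)\le d^{(\beta_\ell)}_{G_\ell}(u,v)\le(1+\eps)d(u,v)$ for all $u,v$.
\end{lemma}
\begin{proof}
The size bound is immediate. No added edge is lighter than the distance of its endpoints, which gives the lower bound. We prove by induction that
\[
d^{(\beta_i)}_{G_i}(u,v)\le(1+\eta)^i d(u,v)\qquad\text{whenever } C'd(u,v)<\rho_i(u).
\]
This is vacuous for $i=0$. For $i=\ell$ it is the lemma, since $\rho_\ell=\infty$.

Assume the claim for $i$, and let $d=d(u,v)$ satisfy $C'd<\rho_{i+1}(u)$. Cut a shortest $u$--$v$ path into segments, starting at $u$. From the current node $x$, a \emph{full} segment extends to the first later node $y$ with $C'd(x,y)\ge\rho_i(x)$. If there is no such node, a final segment extends to $v$. Apply the induction hypothesis to each segment without its last edge, unless nothing remains. This replaces the segment by a walk in $G_i$ that has at most $\beta_i+1$ edges and is at most $(1+\eta)^i$ times as long.

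Arrange the full segments into $q$ windows of $t$ consecutive segments, leaving at most $t$ segments at the end of the path. If $q=0$, we already have a suitable walk with at most $t(\beta_i+1)$ edges. Otherwise, let $y_j$ be the first node of the shortest segment in window $j$, and let $z_j=p_i(y_j)$. Then $\rho_i(y_j)$ is at most $C'/t$ times the length of the window. Insert the detours $y_j,z_j,y_j$ into the walk. Together they cost at most $2CC'd/t\le\eta d$. We get a walk $W$ in $G_i'$ of weight at most $(1+\eta)^{i+1}d\le2d$. The nodes $z_1,\dots,z_q$ cut $W$ into pieces of at most $\beta_i'$ edges each.

Each $z_j$ is within distance $2d$ of $u$, so $\rho_{i+1}(z_j)>(C'-2)d=2Cd$. By ($*$), $z_j$ has a link to $z_{j+1}$ that is no heavier than the piece of $W$ between them. Also, $\delta(z_1,z_j)\le2Cd$, so ($*$) gives $z_j\in U_i(z_1)$ for all $j$. Hence, either $z_1=z_q$, or the third step adds an edge $\{z_1,z_q\}$ that is no heavier than the part of $W$ between these nodes. Taking this shortcut leaves at most $2\beta_i'+1=\beta_{i+1}$ edges.
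\end{proof}

\section{Implementation of the Algorithms}\label{sec:impl}
We first implement Sections~\ref{sec:balls} and~\ref{sec:dist} in the MPC model. The Congested Clique can simulate this implementation, and we then use its larger total bandwidth to handle all pairs. If a size bound that holds w.h.p.\ is violated, the algorithm aborts.

\subsection{Linear Memory MPC Model}
In this model, the edges are spread over machines with $O(n)$ words of memory each. In one round, a machine may send and receive $O(n)$ words. The total memory is the sum over all machines. We use the operations of Lemma~\ref{lem:sort} freely. The next lemma is a form of the source detection procedure of~\cite{CDKL}.

\begin{lemma}\label{lem:detect}
Let $J$ be a weighted graph on $V$ with $m'$ edges, let $S\subseteq V$, and let $1\le a=O(\sqrt n)$. In $O(\beta)$ rounds with $O(m'+na^2)$ total memory, we can find for every node its $a$ nearest nodes of $S$ under $d_J^{(\beta)}$, together with these distances.
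\end{lemma}
\begin{proof}
Run $\beta$ Bellman--Ford iterations in which every node keeps only its best $a$ distinct sources, ordered by value and then by identifier. The truncation is harmless. Indeed, suppose that a best walk from a source $z$ to $x$ has $y$ as its last node before $x$. Any $a$ sources that precede $z$ at $y$ in one iteration also precede $z$ at $x$ in the next.

For one iteration, split $V$ into $a$ blocks of $O(n/a)$ nodes. Direct each edge both ways, sort the edges by the blocks of their tail and head, and cut the edges of each pair of blocks into chunks of size at most $n$. This needs $O(m'/n+a^2)$ chunks. Each chunk goes to its own machine, along with the $O(n)$ words in the lists of its tail block. The machine outputs the best $a$ distinct sources for each node of its head block, which is again $O(n)$ words. These outputs are merged with the old lists by sorting.
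\end{proof}

\begin{lemma}\label{lem:impl}
W.h.p., the graph $G_\ell$ of Lemma~\ref{lem:hopset} can be computed in $O(1)$ rounds with $O(m+nk^3)$ total memory.
\end{lemma}
\begin{proof}
\emph{Algorithm~\ref{alg:group}.} The stored paths take $O(nk\log n)$ words. Each class gets its own machines and a leader. The map $\phi$, the weights, the traces, and the count $M$ are found by sorting and aggregation. The leader receives the weights and the sampled traces, which take $O(n)$ words. It computes $\mathcal Z$, which has at most $3\lambda n/\sqrt\Delta\le n$ entries, and sends it to the machines of the class. They assign their paths to groups locally.

\emph{Algorithm~\ref{alg:grow}.} We form the graphs $F_g$ and count their nodes by sorting and removing duplicates. A graph $F_g$ with fewer than $k$ nodes fits on one machine, which computes $H_g$. The bins are determined by prefix sums. In Line~\ref{l:tuples}, each of the at most $k$ tuples is copied to $k$ machines. Each of them handles $O(n/k)$ nodes $v$, so it receives and outputs $O(n)$ words. In Lines~\ref{l:big}, \ref{l:aside} and~\ref{l:bfs}, every node requests $O(k)$ records of $O(k)$ words. Hence, a phase takes $O(1)$ rounds and $O(nk^2)$ memory.

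\emph{Lemma~\ref{lem:scales}.} The $O(\log n)$ scales run in parallel. For each of them, $G_{\mathrm{sp}}$ is copied to $k$ machines and explored like a tuple. An induced subgraph on fewer than $k$ nodes is collected by fewer than $k^2$ edge lookups. The lookups of all scales are answered together from one copy of $E$. The total memory is $O(m+nk^2\log n)$.

\emph{Section~\ref{sec:dist}.} The skeleton is generated from $O(m+nk)$ pairs. The graph $\Sigma$ and all values $p(v),\pi(v)$ take $O(n)$ words and are copied to every machine. We distribute the nodes so that each machine has $O(n/K)$ of them, with balls $B(v,b(v))$ of total size $O(n)$. A node in a small component brings its component instead. The machine can then evaluate $\delta(v,\cdot)$ and find all $p_i(v)$ and $U_i(v)$ for its nodes. In each of the $\ell=O(1)$ levels, the links come from Lemma~\ref{lem:detect} with $a=K$, and each node collects at most $K^2$ links. This takes $O(m+nK^2)=O(m+nk^3)$ memory. All weights are integers of size $\poly(n)$.
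\end{proof}

Choose $\gamma\le\mu/3$ and apply Lemma~\ref{lem:detect} to $G_\ell$ with $\beta=\beta_\ell$ and $a=|S|$. Lemmas~\ref{lem:hopset} and~\ref{lem:impl} give the following result, which contains part (3) of the Main Theorem.

\begin{theorem}\label{thm:mpc}
Let $S$ be a set of $O(\sqrt n)$ sources. In the MPC model with $O(n)$ words per machine and $O(m+n^{1+\mu}+n|S|^2)$ words in total, a $(1+\eps)$-approximation of all distances from $S$ can be computed in $O(1)$ rounds w.h.p.
\end{theorem}

\subsection{Congested Clique}
By Lemma~\ref{lem:lenzen}, the Congested Clique simulates one round of $O(n)$ linear-memory machines in $O(1)$ rounds. We may therefore use any MPC algorithm with $O(n^2)$ total memory. In particular, Theorem~\ref{thm:mpc} implies part (2) of the Main Theorem.

For all pairs we need one more primitive, a form of the distance-through-sets procedure of~\cite{CDKL}.

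\begin{lemma}\label{lem:pair}
Suppose that every node has an out-list with at most $a$ entries and an in-list with at most $b$ entries, where $1\le a,b\le n$, $ab=O(n)$, and an entry is a node with a value. In $O(1)$ rounds, for all pairs $(u,v)$, both $u$ and $v$ can learn the least sum of the two values over the nodes that occur in the out-list of $u$ and in the in-list of $v$.
\end{lemma}
\begin{proof}
Increase $b$ if necessary, so that $ab=\Theta(n)$. Split $V$ into $a$ blocks of size $O(n/a)$, and also into $b$ blocks of size $O(n/b)$. Use one machine for each of the $ab$ pairs of blocks. It receives the out-lists of its first block and the in-lists of its second block, which take $O(n)$ words. It computes $O(n^2/(ab))=O(n)$ answers. Every node is the recipient of $O(n)$ answers.
\end{proof}

The separate treatment of high-degree nodes below follows~\cite{CDKL,DP}. Cutting a path into three parts is the idea behind distance oracles of stretch $5/3$~\cite{Aga,KR}.

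\begin{theorem}\label{thm:apsp}
In the Congested Clique, a $2$-approximation of APSP can be computed in $O(1)$ rounds w.h.p.
\end{theorem}
\begin{proof}
Let $\gamma=1/10$ and $\alpha=1+\eps=1.01$. Let $G^-$ be the graph on $V$ with those edges of $G$ whose endpoints both have degree below $n^{0.55}$. Apply Lemma~\ref{lem:impl} to $G$ and to $G^-$. Denote the resulting $\beta_\ell$-hop distances by $f_0$ and $f$, respectively. They are symmetric and integral, and
\[
d\le f_0\le\alpha d,\qquad d\le d_{G^-}\le f\le\alpha d_{G^-}.
\]
Now sample nodes into sets $S_0,S_1,S_2$ with probabilities $n^{-0.5}$, $n^{-0.3}$, and $n^{-0.35}$. Using Lemma~\ref{lem:detect}, every node $x$ learns the following.
\begin{itemize}
\item The values $f_0(x,z)$ for the $O(\sqrt n)$ nodes $z\in S_0$.
\item The values $f(x,z)$ for the $O(n^{0.7})$ nodes $z\in S_1\cup S_2$. We process these sources in $O(n^{0.4})$ parallel batches of size $O(n^{0.3})$. The graph has $O(n^{1.55})$ edges, so a batch needs $O(n^{1.6})$ memory and the total is $O(n^2)$.
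\item The lists $L_1(x)$ and $L_2(x)$ of its $\lceil n^{0.31}\rceil$ and $\lceil n^{0.36}\rceil$ nearest nodes under $f$, with their values.
\end{itemize}
For $j\in\{1,2\}$, let $z_j(x)$ be a node of $S_j$ that minimizes $f(x,\cdot)$. The lists do not depend on the samples. So w.h.p.\ every list $L_j(x)$ of full length meets $S_j$, and therefore
\begin{equation}\label{eq:hit}
y\notin L_j(x)\quad\Longrightarrow\quad f(x,z_j(x))\le f(x,y).
\end{equation}
Also, w.h.p.\ every node of degree at least $n^{0.55}$ has a neighbor in $S_0$.

Distances $0$ and $1$ are known exactly. For any other pair $u,v$, we output the least of the following values, taken over both orders of the pair:
\begin{align*}
E_0&=\min_{z\in S_0}\ \bigl(f_0(u,z)+f_0(z,v)\bigr),\\
E_1&=f(u,z_1(u))+f(z_1(u),v),\\
E_2&=\min_{x\in L_1(u)}\ \bigl(f(u,x)+f(x,z_2(x))+f(z_2(x),v)\bigr),\\
E_3&=\min_{x\in L_1(u),\ y\in L_2(x)\cap L_1(v)}\ \bigl(f(u,x)+f(x,y)+f(y,v)\bigr).
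\end{align*}
To compute them, $u$ first collects $z_2(x)$ and $L_2(x)$, with their values, for all $x\in L_1(u)$. Each $E_i$ is then an instance of Lemma~\ref{lem:pair}, in which the last summand comes from the in-list of $v$. Up to constant factors, the list sizes $(a,b)$ are $(n^{0.5},n^{0.5})$, $(1,n^{0.7})$, $(n^{0.31},n^{0.65})$, and $(n^{0.67},n^{0.31})$. In each case, $ab=O(n)$.

By the triangle inequality, no $E_i$ is below $d=d(u,v)$. Suppose that $2\le d<\infty$, let $P$ be a shortest $u$--$v$ path, and let $\theta=\lceil d/3\rceil$. We claim that the output is at most $\alpha^2(d+2\theta)$.

If $P$ has a node of degree at least $n^{0.55}$, then $E_0\le\alpha(d+2)$. Otherwise, $P$ lies in $G^-$. Choose $x$ and $y$ on $P$, in this order from $u$, so that they cut $P$ into three parts of length at most $\theta$. There are three cases.
\begin{enumerate}
\item If $x\notin L_1(u)$, then $f(u,z_1(u))\le\alpha\theta$ by~\eqref{eq:hit}, and so $E_1\le\alpha\theta+\alpha(\alpha\theta+d)$. The case $y\notin L_1(v)$ is symmetric.
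\item If $x\in L_1(u)$ and $y\notin L_2(x)$, then $f(x,z_2(x))\le\alpha\theta$ by~\eqref{eq:hit}, and so $E_2\le\alpha d(u,x)+\alpha\theta+\alpha(\alpha\theta+d(x,v))$.
\item If $x\in L_1(u)$ and $y\in L_2(x)\cap L_1(v)$, then $E_3\le\alpha d$.
\end{enumerate}
All these bounds are at most $\alpha^2(d+2\theta)$, which proves the claim.

For $d\ge5$, we have $d+2\theta\le(5d+4)/3\le29d/15$, and $\alpha^2\cdot29/15<2$. For $d=2,3,4$, the bound $\alpha^2(d+2\theta)$ is less than $5$, $6$, and $9$, respectively. The output is an integer, so it is at most $2d$ in these cases too.
\end{proof}

This proves part (1) of the Main Theorem.

\section{Concentration Inequalities and Other Tools}
\begin{lemma}[Chernoff Bound and Hitting]\label{lem:chernoff}
Let $Y$ be a sum of independent indicator variables. Then $\Pr[Y=0]\le e^{-\mathbb E[Y]}$, and $\Pr[Y\ge2a]\le e^{-a/3}$ for every $a\ge\mathbb E[Y]$.
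\end{lemma}

A \emph{$t$-spanner} of a graph is a spanning subgraph in which all distances are at most $t$ times as large.

\begin{lemma}[Spanners~\cite{CDMV}]\label{lem:spanner}
Given an integer $t\ge1$ and a graph with $N$ nodes, $M$ edges, and positive integer weights bounded by $\poly(N)$, an $O(t)$-spanner with $O(N^{1+1/t})$ edges can be computed deterministically in $O(1)$ MPC rounds, with $O(N)$ words per machine and $O(N+M)$ words in total.
\end{lemma}

\begin{lemma}[Sorting~\cite{GSZ}]\label{lem:sort}
With $\Theta(n)$ words per machine, sorting and prefix sums on $\poly(n)$ items take $O(1)$ rounds and linear total memory w.h.p. Consequently, aggregation by key and the delivery of requested records, including many copies of one record, take $O(1)$ rounds and total memory linear in the size of the input and output.
\end{lemma}

\begin{lemma}[Routing~\cite{Len}]\label{lem:lenzen}
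In the Congested Clique, if every node is the source and the destination of $O(n)$ one-word messages, then all messages can be delivered in $O(1)$ rounds.
\end{lemma}

\end{document}
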